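\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[The generic Waring problem for small families of forms]{The Solution to the Generic Waring Problem for Small Families of Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the space $S_d$ of forms of degree $d$ in $n$ variables, we take any number of arbitrary subspaces, each of dimension at most $(\dim S_d)^{1/144}$. We prove that their general translates under $GL_n$ either are linearly independent or span $S_d$. As a consequence we solve the generic Waring Problem for every irreducible invariant family of summands whose dimension satisfies the same bound: the number of summands is exactly the one given by a count of parameters. For sums of monomials in linear forms, in degree at least three and in at least five variables, we reach this conclusion with finitely many possible exceptions. We also prove the conjecture of Arrondo and Bernardi on products of linear forms in all but finitely many cases.
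\end{abstract}

\maketitle

\section{Introduction}

Let $S=k[x_1,\ldots,x_n]$, with $k$ algebraically closed of characteristic zero, and set $D=\dim S_d$. Every irreducible variety $\XX\subset\PP(S_d)$ which is invariant under $GL_n$ has its own {\it Waring Problem}: how many forms of $\XX$ must be added to obtain the generic form of degree $d$? We call this number the {\it generic $\XX$-rank}. If $N=\dim\XX+1$, the secant variety $\sigma_r(\XX)$ has dimension at most $\min\{rN,D\}-1$. We say that $\XX$ is {\it non-defective} if equality holds for every $r$. The generic $\XX$-rank is then $\lceil D/N\rceil$.

For powers of linear forms the problem was solved by Alexander and Hirschowitz \cite{AH95}. Carlini, Catalisano and Geramita \cite{CCG11} computed the Waring rank of every monomial, compared it with that of the generic form, and ended by considering varieties of reducible forms. Later, Catalisano, Chiantini, Geramita and Oneto \cite{CCGO} proposed to use the monomials $L_1^{d_1}\cdots L_t^{d_t}$ themselves as summands, the $L_i$ being linear forms. They settled the binary case and the case $r=2$, and obtained partial results for more summands.

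Complete answers are known for few other families. The monomial $L_1^{d-1}L_2$ is treated in \cite{AV18}. For $L_1\cdots L_d$ with $d\geq3$, Arrondo and Bernardi \cite{AB11} conjectured non-defectivity, and this is known for $n\leq4$ and for $d=3$, see \cite{Abo14,TV21}. Ottaviani's conjecture on powers of forms of higher degree is known for binary forms \cite{LORS} and, for exponents at least three, for ternary forms \cite{DH26}. The most general result is due to Blomenhofer and Casarotti \cite{BC23}, who build on ideas of \AA dlandsvik \cite{Adl88} and Nenashev \cite{Nen17}. They show that, for any invariant $\XX$, the variety $\sigma_r(\XX)$ has the expected dimension when
\[|r-D/N|\geq N.\]
The values of $r$ left open are precisely those around the generic rank. In this paper we settle all of them, under a hypothesis on the dimension alone:
\[\mbox{\it if $D\geq N^{144}$, then $\XX$ is non-defective.}\]

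This is a consequence of a statement of linear algebra, Theorem \ref{mainthm}. For {\it arbitrary} subspaces $W_1,\ldots,W_r\subset S_d$ of dimension at most $D^{1/144}$, and for general $g_i\in GL_n$, we show that
\[\dim(g_1W_1+\cdots+g_rW_r)=\min\Big\{\sum\dim W_i,\ D\Big\}.\]

Our approach has two parts. A variant of the stationarity lemma of \cite{BC23} gives this formula up to a small error. We remove the error by degenerating groups of subspaces so that one vector of the limit can still be chosen. Degenerations with a free condition go back to Hartshorne and Hirschowitz \cite{HH82}, and stationarity was combined with the Horace method, for Segre--Veronese varieties, in \cite{Bal24,ABGO}. The main point here is to construct such degenerations knowing nothing about the $W_i$, see Lemmas \ref{lineLEM} and \ref{orderLEM}.

Among the applications, Corollary \ref{monomialCOR} solves the problem of \cite{CCGO} for $n\geq5$ and $d\geq3$, and proves the conjecture of \cite{AB11}, in both cases up to finitely many possible exceptions, which we do not determine. Reducible forms and powers are treated in Corollaries \ref{reducibleCOR} and \ref{powersCOR}, and unions of arbitrary schemes in Corollary \ref{schemesCOR}.

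\section{Basic facts}

We write $G=GL_n$ and recall that $S_d$ is an irreducible $G$-module. The ring $T=k[y_1,\ldots,y_n]$ acts on $S$ by $y_i=\partial/\partial x_i$.

A {\it list} is a finite sequence $\cA=(W_1,\ldots,W_r)$ of non-zero subspaces of $S_d$, with repetitions allowed. Its {\it size} and its {\it rank} are
\[|\cA|=\sum\dim W_i,\qquad \rho(\cA)=\max_{g_1,\ldots,g_r\in G}\dim\sum g_iW_i.\]
The maximum is attained for general $g_i$, and we may take one of them to be the identity. The list is {\it independent} if $\rho(\cA)=|\cA|$, and {\it dependent} otherwise. It is {\it spanning} if $\rho(\cA)=D$. It has {\it maximal rank} if it is independent or spanning. Since $S_d$ is irreducible, appending a member to a list which is not spanning increases the rank.

A {\it limit} of $\cA$ is a subspace $Z$ of dimension $|\cA|$ which lies in the closure, in the Grassmannian, of the set of direct sums $\bigoplus g_iW_i$. The limits of $\cA$ form a closed $G$-stable set. By semicontinuity,
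\begin{equation}\label{limitEQ}
\rho(\cA,\cR)\geq\rho(Z,\cR)\quad\mbox{for every list }\cR.
\end{equation}

The {\it Borel group} consists of the $g\in G$ such that $gx_j\in\langle x_1,\ldots,x_j\rangle$ for all $j$. By Borel's fixed point theorem, the closure of the Borel orbit of any subspace contains a {\it Borel-fixed} subspace. Such a subspace is spanned by monomials, and it is closed under replacing a factor $x_j$ of a monomial with $x_i$, for $i<j$.

We start with the stationarity argument of \cite{BC23}, adapted to subspaces of different kinds and to the presence of a fixed subspace.

\begin{lem}\label{statLEM}
Let $A\subset S_d$ be a subspace which is stable under a subgroup $P\subset G$. Let $(W_1,\ldots,W_r,W)$ be a list such that $gW\cap(A+\sum g_iW_i)\neq0$ for general $g,g_i$. Then, by appending to $(W_1,\ldots,W_r)$ fewer than $\dim W$ repetitions of its members, we can obtain a list $(Y_1,\ldots,Y_s)$ with the following property. There is a $P$-stable subspace $C$ such that $C\cap W\neq0$ and
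\[C\subset A+\sum g_iY_i\quad\mbox{for general }g_i.\]
\end{lem}
\begin{proof}
For a list $(Y_1,\ldots,Y_s)$ and $\mathbf g\in G^s$, set
\[\Sigma(\mathbf g)=A+\sum g_iY_i,\qquad I(g,\mathbf g)=gW\cap\Sigma(\mathbf g).\]
Start from $(W_1,\ldots,W_r)$. As long as repeating some member increases the general dimension of $I(g,\mathbf g)$, repeat that member. This dimension starts from at least $1$, so we stop after fewer than $\dim W$ steps.

For the final list, take $g,\mathbf g,\mathbf g'$ general. Replacing $g_i$ with $g_i'$ does not change $I(g,\mathbf g)$. Indeed, the old and the new space both lie in $gW\cap(\Sigma(\mathbf g)+g_i'Y_i)$, and the three spaces have the same dimension. Replacing one entry at a time we get $I(g,\mathbf g)=I(g,\mathbf g')$.

Let $\Omega\subset G^s$ be the open set where $\dim\Sigma$ is maximal, and let $C=\bigcap_{\mathbf g'\in\Omega}\Sigma(\mathbf g')$. The diagonal action of $P$ preserves $\Omega$, so $C$ is $P$-stable. For general $g,\mathbf g$, the inclusion $I(g,\mathbf g)\subset\Sigma(\mathbf g')$ holds for general $\mathbf g'$, and it is a closed condition on $\mathbf g'\in\Omega$. Thus $0\neq I(g,\mathbf g)\subset C$. So $gW\cap C\neq0$ for general $g$, and hence for every $g$.
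\end{proof}

\begin{lem}\label{approxLEM}
Let $\cA=(W_1,\ldots,W_r)$ be a list whose members have dimension at most $N$.
\begin{enumerate}
\item If $\cA$ is dependent, and $j$ is the least index for which $(W_1,\ldots,W_j)$ is dependent, then $\cA$ becomes spanning after appending fewer than $\dim W_j$ repetitions of its members. In particular, $\rho(\cA)\geq D-N^2$.
\item If $|\cA|>D+N^3$, then $\cA$ is spanning.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply Lemma \ref{statLEM} to $(W_1,\ldots,W_j)$ with $A=0$ and $P=G$. Irreducibility gives $C=S_d$. For (2), remove $N^2$ members. The remaining list has size greater than $D$, so it is dependent and has rank at least $D-N^2$. Each member that we put back increases the rank, until it reaches $D$.
\end{proof}

We say that a list $\cL$ is {\it flexible} if there are subspaces $0\neq U\subset U'\subset S_d$, with $\dim U<|\cL|<\dim U'$, such that
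\begin{equation}\label{flexEQ}
\rho(\cL,\cR)\geq\min\big\{\rho(U,\cR)+|\cL|-\dim U,\ \rho(U',\cR)\big\}
\end{equation}
for every list $\cR$.

\begin{rem}\label{flexREM}
To check \eqref{flexEQ} it is enough to find, for each subspace $R\subset S_d$, a limit $Z$ of $\cL$ such that
\[\dim(Z+R)\geq\min\big\{\dim(U+R)+|\cL|-\dim U,\ \dim(U'+R)\big\}.\]
To see this, take for $R$ a general sum of translates of the members of $\cR$.

In particular, $\cL$ is flexible if it has two distinct limits $Z_1,Z_2$ containing a common hyperplane $U$. In fact, set $U'=Z_1+Z_2$. Either $U'\subset U+R$, or one of the $Z_i$ satisfies $\dim(Z_i+R)=\dim(U+R)+1$.

Finally, if $Z$ is a limit of $\cA$ and $(Z,\cA')$ is flexible, then $(\cA,\cA')$ is flexible with the same $U$ and $U'$, by \eqref{limitEQ}.
\end{rem}

The next lemma shows that many flexible sublists turn approximate statements into an exact one.

\begin{lem}\label{exactLEM}
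Let $\cA=(\cL_1,\ldots,\cL_q,\cR)$, where $\cL_i$ is flexible with subspaces $U_i\subset U_i'$. Let $\kappa,\lambda\geq0$, and suppose that every list $\cC$ obtained by replacing each $\cL_i$ with either $U_i$ or $U_i'$ has these two properties:
\begin{enumerate}
\item[(a)] if $\cC$ is dependent, then $\rho(\cC)\geq D-\kappa$;
\item[(b)] if $|\cC|>D+\lambda$, then $\cC$ is spanning.
\end{enumerate}
If $q\geq2\kappa+\lambda$, then $\cA$ has maximal rank.
\end{lem}
\begin{proof}
Applying \eqref{flexEQ} $q$ times, we find one of the lists $\cC$ such that
\[\rho(\cA)\geq\rho(\cC)+c.\]
Here $c$ is the sum of the numbers $|\cL_i|-\dim U_i$ over the indices for which $U_i$ was chosen. There are at most $c$ such indices, and each of the other indices increases the size. Hence
\[|\cC|\geq|\cA|-c+\max\{q-c,0\}.\]

Suppose that $\cA$ does not have maximal rank. Then $\cC$ is dependent, for otherwise $\rho(\cA)\geq|\cC|+c\geq|\cA|$. By (a) we have $\rho(\cA)\geq D-\kappa+c$. Since $\rho(\cA)$ is less than both $D$ and $|\cA|$, we get $c<\kappa$ and $|\cA|-c>D-\kappa$. Thus $|\cC|>D+q-2\kappa\geq D+\lambda$. By (b), $\rho(\cA)\geq\rho(\cC)=D$, a contradiction.
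\end{proof}

We now turn to the construction of flexible lists. For a subspace $B\subset S_1$, let $B^\perp\subset T_1$ be its annihilator. For $a\geq0$ we set
\[\Theta_d(B,a)=\{F\in S_d:\ (B^\perp)^aF=0\}.\]
Thus $\Theta_d(B,0)=0$, and $\Theta_d(B,a)=B^{d-a+1}S_{a-1}$ for $1\leq a\leq d+1$. The first part of the next lemma is a standard regularity bound, compare \cite{CH03}.

\begin{lem}\label{fatLEM}
Let $B_1,\ldots,B_t\subset S_1$ satisfy $B_i\cap B_j=0$ for $i\neq j$. Suppose that $F_1+\cdots+F_t=0$, with $F_i\in\Theta_d(B_i,a_i)$.
\begin{enumerate}
\item If $\sum a_i\leq d+1$, then all the $F_i$ are zero.
\item If $d\geq1$, $\sum a_i=d+2$ and all the $a_i$ are positive, then $(B_j+B_l)^\perp$ annihilates all the $F_i$, for any $j\neq l$.
\end{enumerate}
\end{lem}
\begin{proof}
Any $\partial\in T_1$ maps $\Theta_d(B,a)$ into $\Theta_{d-1}(B,a)$. If $\partial\in B^\perp$ and $a>0$, it maps it into $\Theta_{d-1}(B,a-1)$.

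We prove (1) by induction on $d$. There is nothing to prove if at most one $a_i$ is positive. So assume $a_1,a_2>0$, which forces $d\geq1$. Differentiating the relation and using induction, we see that $B_1^\perp$ and $B_2^\perp$ annihilate all the $F_i$. As $B_1^\perp+B_2^\perp=T_1$, the $F_i$ are zero.

For (2), differentiate by $\partial\in B_j^\perp\cap B_l^\perp$. This lowers $d$ by one and $\sum a_i$ by two, so (1) applies.
\end{proof}

\begin{rem}\label{binaryREM}
Let $n=2$, and let $p_1,\ldots,p_t$ be pairwise independent linear forms. By Lemma \ref{fatLEM}(1), the spaces $p_i^{d-a_i+1}S_{a_i-1}$ are independent if $\sum a_i\leq d+1$. Lowering some of the $a_i$, we see that they span $S_d$ if $\sum a_i\geq d+1$. Every non-zero Borel-fixed subspace has the form $x_1^{d-a+1}S_{a-1}$. Hence, by \eqref{limitEQ}, every list of spaces of binary forms has maximal rank.
\end{rem}

Fix an integer $b$ with $0\leq b\leq n-2$, and let $B=\langle x_1,\ldots,x_{b+1}\rangle$. The {\it weight} of a monomial is its degree in $x_{b+2},\ldots,x_n$. We write $V_j\subset S_d$ for the span of the monomials of weight $j$, and we use $V_{<j}$, $V_{\geq j}$, etc.\ in the obvious way. The {\it order} of a Borel-fixed subspace $W\neq0$ is the least $a$ such that $W\subset V_{<a}$. If $W$ has order $a$, then
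\begin{equation}\label{orderEQ}
x_1^{d-a+1}k[x_1,\ldots,x_{b+2}]_{a-1}\subset W\subset\Theta_d(B,a).
\end{equation}

\begin{lem}\label{lineLEM}
Let $n\geq3b+4$ and $t\geq3$. Let $\cL=(W_1,\ldots,W_t)$ be a list of Borel-fixed subspaces whose orders satisfy $a_1+\cdots+a_t=d+2$. Then $\cL$ is flexible, with $\dim U'=|\cL|+1$.
\end{lem}
\begin{proof}
Notice that $1\leq a_i\leq d$ for all $i$. Write $S_1=L\oplus E$ with $\dim L=2$. Choose pairwise independent $p_1,\ldots,p_t\in L$ and general subspaces $E_1,\ldots,E_t\subset E$ of dimension $b$. The sum of any three of the $E_i$ is direct. Set
\[B_i=\langle p_i\rangle\oplus E_i,\qquad\Theta_i=\Theta_d(B_i,a_i).\]
Replace $W_i$ with its image under an element of $G$ which takes $x_1$ to $p_i$, $B$ to $B_i$, and $x_{b+2}$ into $L$. By \eqref{orderEQ} we then have
\[\Theta_i\cap k[L]_d=p_i^{d-a_i+1}k[L]_{a_i-1}\subset W_i\subset\Theta_i.\]

We claim that the $W_i$ satisfy exactly one relation $\sum F_i=0$, up to a scalar. The $B_i$ meet pairwise in zero, and
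\[(B_1+B_2)\cap(B_1+B_3)\cap(B_2+B_3)=L.\]
By Lemma \ref{fatLEM}(2), in any relation the $F_i$ are annihilated by $L^\perp$, that is, they lie in $k[L]_d$. The dimensions of the spaces $\Theta_i\cap k[L]_d$ add up to $d+2$, so a non-trivial relation exists. By Lemma \ref{fatLEM}(1), a relation is trivial as soon as one $F_i$ is divisible by $p_i^{d-a_i+2}$, and for a given $i$ this is a single linear condition. This proves the claim. It also shows that, in the non-trivial relation, the exact power of $p_i$ dividing $F_i$ is $p_i^{d-a_i+1}$. In particular, $U=\sum W_i$ has dimension $|\cL|-1$.

Choose $\partial_i\in T_1$ with $\partial_ip_i=1$, and let $F_i'=\partial_iF_i$. For $z\in E$, the substitution $g_\tau:\ell\mapsto\ell+\tau(\partial_i\ell)z$ on $S_1$ gives
\[g_\tau F_i+\sum_{j\neq i}F_j=\tau zF_i'+O(\tau^2).\]
Therefore, if $zF_i'\notin U$, the sum $g_\tau W_i+\sum_{j\neq i}W_j$ is direct for general $\tau$, and it tends to $U+\langle zF_i'\rangle$ as $\tau\to0$. By Remark \ref{flexREM}, it remains to show that the forms $zF_i'$, for all $z$ and $i$, span a space of dimension at least two modulo $U$.

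Each $\Theta_i$ is graded by the degree in $E$. Its part of degree one is
\[E\cdot H_i+E_i\cdot F_i',\qquad\mbox{where } H_i=p_i^{d-a_i+1}k[L]_{a_i-2},\]
because $H_i\oplus\langle F_i'\rangle=p_i^{d-a_i}k[L]_{a_i-1}$. This part has dimension $(n-2)(a_i-1)+b$. By Remark \ref{binaryREM}, the spaces $H_i\oplus\langle F_i'\rangle$ span $k[L]_{d-1}$. Hence the forms $zF_i'$, together with the degree one parts of the $\Theta_i$, span $E\cdot k[L]_{d-1}$. Modulo $\sum\Theta_i$, which contains $U$, the $zF_i'$ thus span a space of dimension at least
\[(n-2)d-(n-2)(d+2-t)-tb=(t-3)(n-2-b)+(n-2-3b)\geq2.\qedhere\]
\end{proof}

The orders of the given subspaces need not add up to $d+2$. We repair this by merging many of them into one subspace of prescribed order.

\begin{lem}\label{orderLEM}
Let $\cA=(W_1,\ldots,W_r)$ be a list of subspaces of $V_{\leq e}$, each of dimension at most $N$. Let $j\leq d$ satisfy
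\[\dim V_j>\dim V_{<e}+N^2+N,\qquad\dim V_{<j}<|\cA|\leq\dim V_{<j}+N.\]
Then $\cA$ has a Borel-fixed limit of order $j+1$.
\end{lem}
\begin{proof}
Let $P$ be the stabilizer of $B'=\langle x_{b+2},\ldots,x_n\rangle$. The $V_i$ are irreducible and pairwise non-isomorphic under $GL(B)\times GL(B')$. Moreover $x_n\partial/\partial x_1$ is in the Lie algebra of $P$, and it maps $V_i$ non-trivially to $V_{i+1}$ for $i<d$. So the $P$-stable subspaces of $S_d$ are exactly the $V_{\geq i}$.

Suppose that the sum $V_{>j}+\sum g_iW_i$ is not direct for general $g_i$. Apply Lemma \ref{statLEM}, with $A=V_{>j}$, to the first member at which directness fails. The resulting $P$-stable subspace meets $V_{\leq e}$, and so it contains $V_{\geq e}$. Hence
\[\dim V_{\geq e}\leq\dim V_{>j}+|\cA|+N^2\leq D-\dim V_j+N+N^2,\]
contrary to the hypothesis.

Thus there is a direct sum $\Sigma=\bigoplus g_iW_i$ with $\Sigma\cap V_{>j}=0$. Multiply $x_{b+2},\ldots,x_n$ by $\tau$ and let $\tau\to0$. Then $\Sigma$ tends to the span of the lowest weight parts of its elements, which is a limit of $\cA$ contained in $V_{\leq j}$. The Borel group preserves $V_{\leq j}$, so $\cA$ also has a Borel-fixed limit contained in $V_{\leq j}$. This limit is too big to lie in $V_{<j}$, and so its order is $j+1$.
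\end{proof}

We conclude with some estimates for the numbers $\beta(u,v)=\binom{u+v}{u}$.

\begin{lem}\label{binomLEM}
Let $u,v,w$ be non-negative integers.
\begin{enumerate}
\item The function $\beta(u,v)^{1/u}$ is non-increasing in $u\geq1$, and $\beta(u,v)^{1/v}$ is non-increasing in $v\geq1$. Also, $\beta(u,v+w)\leq\beta(u,v)\beta(u,w)$.
\item If $v\leq w$ and $w\geq1$, then $\log\beta(u,v)/\log\beta(u,w)$ is non-increasing in $u\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from $\beta(u,v)=\prod_{i=1}^u(1+v/i)$ and from the symmetry of $\beta$. For (2) we may assume $v\geq1$. By the same formula, it is enough to show that $\log(1+vx)/\log(1+wx)$ is non-decreasing for $x>0$. Its logarithmic derivative is $(\phi(vx)-\phi(wx))/x$, where $\phi(z)=z/((1+z)\log(1+z))$. The function $\phi$ is decreasing, since $(1+z)\log(1+z)$ is convex and vanishes at $0$.
\end{proof}

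\section{Main result and applications}

\begin{thm}\label{mainthm}
Let $W_1,\ldots,W_r\subset S_d$ be subspaces of dimension at most $N$, and suppose that $\dim S_d\geq N^{144}$. Then, for general $g_1,\ldots,g_r\in GL_n$,
\[\dim(g_1W_1+\cdots+g_rW_r)=\min\Big\{\sum_{i=1}^r\dim W_i,\ \dim S_d\Big\}.\]
\end{thm}
\begin{proof}
We discard the zero subspaces and show that $\cA=(W_1,\ldots,W_r)$ has maximal rank. This is clear for $N=1$, and it is Remark \ref{binaryREM} for $n=2$. So let $N\geq2$ and $n\geq3$. By \eqref{limitEQ} we may assume that all the $W_i$ are Borel-fixed. Set
\[\theta=D^{1/12}\geq N^{12},\qquad K=\lfloor5\theta^5\rfloor.\]

\smallskip
\noindent{\it Claim. Every sublist of $\cA$ of size at least $K$ contains a flexible sublist with $\dim U'\leq K$.}
\smallskip

We first show that the Claim implies the theorem. We may assume that $\cA$ is dependent, so that $|\cA|>D-N^2\geq D/2$ by Lemma \ref{approxLEM}. Set
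\[\kappa=NK,\qquad\lambda=N\kappa,\qquad q=2\kappa+\lambda\leq2N^2K.\]
Since $\theta^2\geq2^{22}N^2$, we have $qK\leq50N^2\theta^{10}\leq D/10$. So we can use the Claim $q$ times and, after reordering, write $\cA=(\cL_1,\ldots,\cL_q,\cR)$. Here $|\cR|\geq D/2-qK\geq N\kappa$, and thus $\cR$ has at least $\kappa$ members.

Let $\cC=(Y_1,\ldots,Y_q,\cR)$, where $Y_i$ is $U_i$ or $U_i'$. The list $(Y_1,\ldots,Y_q)$ is independent by Lemma \ref{approxLEM}(1), because its size is at most $qK<D-K^2$. Hence, if $(Y_1,\ldots,Y_q,\cR')$ is dependent for a sublist $\cR'$ of $\cR$, the first dependence occurs at a member of dimension at most $N$. By Lemma \ref{approxLEM}(1) again,
\[\rho(Y_1,\ldots,Y_q,\cR')\geq D-NK=D-\kappa.\]
Taking $\cR'=\cR$ gives property (a) of Lemma \ref{exactLEM}. If $|\cC|>D+\lambda$, remove $\kappa$ members of $\cR$. What remains is dependent, so it has rank at least $D-\kappa$. Putting these members back, we see that $\cC$ is spanning. This is property (b), and Lemma \ref{exactLEM} shows that $\cA$ has maximal rank.

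To prove the Claim we consider two cases, according to the number of variables.

\smallskip
{\it Suppose that $n\geq4$.} Set $m=n-1$, so that $D=\beta(m,d)$. From $D\geq\binom{d+3}{3}\geq(d+2)^3/8$ we get
\begin{equation}\label{dEQ}
(d+2)N\leq2\theta^4N\leq\theta^5.
\end{equation}
Let $b$ be the largest integer such that $\beta(b,d)\leq\theta$, and use it to define weights and orders. By Lemma \ref{binomLEM}(1), $b\leq m/12$. In particular $n\geq3b+4$ and $m-b\geq3$.

Let $e+1$ be the largest order of a member of $\cA$. By \eqref{orderEQ} we have $\beta(b+1,e)\leq N$, and so Lemma \ref{binomLEM}(2) gives
\[\frac{\log\beta(m,e)}{\log D}\leq\frac{\log\beta(b+1,e)}{\log\beta(b+1,d)}\leq\frac{\log N}{\log\theta}\leq\frac1{12}.\]
Thus $\beta(m,e)\leq\theta$, and $e\leq d/12$ by Lemma \ref{binomLEM}(1).

If $e=0$, any $d+2$ members form a flexible list by Lemma \ref{lineLEM}, and the Claim follows from \eqref{dEQ}. So assume $e\geq1$. Then $d\geq12$, and all the orders are at most $d/6$. Counting monomials, for $1\leq j\leq d$ we have
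\begin{equation}\label{countEQ}
\dim V_j\geq\beta(m-b-1,j),\qquad\dim V_{<j}\leq\theta\,\beta(m-b,j-1).
\end{equation}
In particular $\dim V_{<e}\leq\theta^2$.

Let $J\geq1$ be the least integer such that $\beta(m-b-1,J)\geq2\theta^2$. Since $(m-b)/(m-b-1)\leq3/2$, Lemma \ref{binomLEM}(1) yields
\[\beta(m-b,J-1+e)\leq\beta(m-b-1,J-1)^{3/2}\,\beta(m,e)<3\theta^4<\theta^5.\]
The same lemma gives $\beta(m-b,d)\geq\theta^{11}$, and then $J-1+e<5d/11<d/2$. By \eqref{countEQ}, every $j$ with $J\leq j\leq J+e$ therefore satisfies
\begin{equation}\label{jEQ}
j<d/2+1,\qquad\dim V_{<j}<3\theta^5,\qquad\dim V_j\geq2\theta^2>\dim V_{<e}+N^2+N.
\end{equation}

Now pick members of the given sublist, one at a time, until the sum $\alpha$ of their orders satisfies $d+1-\alpha\leq J+e$. Call this list $\cA'$ and set $j=d+1-\alpha$. Each order is at most $e+1$, so $J\leq j\leq J+e$. As $d/2<\alpha\leq d$, the list $\cA'$ has at least $4$ and at most $d$ members. Next pick further members, forming a list $\cA''$, until $|\cA''|$ first exceeds $\dim V_{<j}$. By \eqref{dEQ} and \eqref{jEQ}, the total size used is at most
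\[dN+3\theta^5+N\leq4\theta^5<K,\]
so we never run out of members.

By Lemma \ref{orderLEM}, the list $\cA''$ has a Borel-fixed limit $Z$ of order $j+1$. The orders of the members of $(Z,\cA')$ add up to $d+2$. By Lemma \ref{lineLEM} and Remark \ref{flexREM}, the list $(\cA'',\cA')$ is flexible, with $\dim U'\leq4\theta^5+1\leq K$.

\smallskip
{\it Now suppose that $n=3$.} We take $b=0$ and $j=3N^3$. Then $\dim S_j\leq N^9<K<D$, and in particular $j<d$. From the given sublist choose a list $\cL$ such that
\[\dim S_{j-1}+N^3<|\cL|\leq\dim S_{j-1}+N^3+N\leq\dim S_j-N^2.\]

Let $i$ be $j-1$ or $j$. The map $\pi_i=y_1^{d-i}:S_d\to S_i$ has kernel $V_{>i}$. A member $W$ of $\cL$ has order at most $N$ by \eqref{orderEQ}, so we can write $W=x_1^{d-i}W^{(i)}$ with $W^{(i)}\subset S_i$. Since $W$ is Borel-fixed, every monomial of degree $i$ dividing a monomial of $W$ is in $W^{(i)}$. Thus $T_{d-i}W\subset W^{(i)}$, and so $\pi_i(gW)\subset gW^{(i)}$ for all $g\in G$. Equality holds for the identity, and hence for general $g$.

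By Lemma \ref{approxLEM}, used in degrees $j$ and $j-1$, the list of the $W^{(j)}$ is independent and the list of the $W^{(j-1)}$ is spanning. So a general sum $\Sigma$ of translates of the members of $\cL$ is direct, meets $V_{>j}$ in zero, and maps onto $S_d/V_{\geq j}$. Passing to lowest weight parts, as in Lemma \ref{orderLEM}, we find a limit $V_{<j}\oplus Z'$ of $\cL$, where $Z'$ is a non-zero proper subspace of $V_j=x_1^{d-j}k[x_2,x_3]_j$.

Set $U=V_{<j}$ and $U'=V_{\leq j}$. Given a subspace $R\subset S_d$, let $R'=V_j\cap(U+R)$. By Remark \ref{binaryREM}, for a general change $g$ of the variables $x_2,x_3$ we have $gZ'\cap R'=0$ or $gZ'+R'=V_j$. The limit $Z=U\oplus gZ'$ accordingly satisfies $\dim(Z+R)=\dim(U+R)+\dim Z'$ or $Z+R=U'+R$. By Remark \ref{flexREM}, the list $\cL$ is flexible, and $\dim U'=\dim S_j\leq K$. This proves the Claim and the theorem.
\end{proof}

\begin{rem}
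A bound on $N$ is necessary. Two translates of $x_1S_1\subset S_2$ always meet, and for $n\geq3$ they do not span $S_2$. Here $N=n$ and $D=n(n+1)/2$, so the theorem fails for every exponent smaller than $2$. We do not know the best exponent.
\end{rem}

We now draw some consequences of Theorem \ref{mainthm}.

\subsection{On the rank of the generic form}

We first extend the Alexander--Hirschowitz theorem to all small invariant varieties.

\begin{cor}\label{rankCOR}
Let $\XX\subset\PP(S_d)$ be an irreducible $GL_n$-invariant variety, and let $N=\dim\XX+1$. If $D\geq N^{144}$, then $\XX$ is non-defective and the generic $\XX$-rank is $\lceil D/N\rceil$. More generally, the join of any number of such varieties $\XX_1,\ldots,\XX_r$ has dimension $\min\{\sum(\dim\XX_i+1),D\}-1$.
\end{cor}
\begin{proof}
Let $W_i$ be the tangent space to the cone over $\XX_i$ at a smooth point $F_i$. The cone over the join is the closure of the image of the addition map on the product of these cones. The differential of this map at $(g_1F_1,\ldots,g_rF_r)$ has image $\sum g_iW_i$. The conclusion follows from Theorem \ref{mainthm}.
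\end{proof}

\subsection{Sums of monomials}

Let $M=Z_1^{d_1}\cdots Z_t^{d_t}$ be a monomial of degree $d$ with all $d_i>0$. As in \cite{CCGO}, we let $\XX_M\subset\PP(S_d)$ be the variety of the forms $L_1^{d_1}\cdots L_t^{d_t}$, where $L_i\in S_1$. It has dimension $t(n-1)$, and Corollary \ref{rankCOR} applies to it. In this case we can do much better, because a single tangent space is already flexible. The degeneration we use is an analogue of the collision of three double points, compare \cite{GM19}.

\begin{cor}\label{monomialCOR}
If $n\geq5$, $t\geq3$ and $D\geq3(t(n-1)+2)^3$, then $\XX_M$ is non-defective. Consequently:
\begin{enumerate}
\item $\XX_M$ is non-defective for all but finitely many pairs $(n,M)$ with $n\geq5$ and $d\geq3$;
\item the variety of products of $d$ linear forms is non-defective for all but finitely many pairs $(n,d)$ with $d\geq3$.
\end{enumerate}
\end{cor}
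\begin{proof}
Let $N=t(n-1)+1$. At $F=\prod L_i^{d_i}$, the differential of the parameterization has image $W_F=\sum(F/L_i)S_1$. If the $L_i$ are pairwise independent, then $\dim W_F=N$, because a relation $\sum(F/L_i)u_i=0$ forces $L_i$ to divide $u_i$. As in Corollary \ref{rankCOR}, it is enough to find one such $F$ for which every list of copies of $W_F$ has maximal rank.

Fix pairwise independent $L_4,\ldots,L_t\in\langle x_4,x_5\rangle$ and let $Q=L_4\cdots L_t$. If $t=3$, we put $Q=1$ and $W_Q=k$. For $i=1,2,3$ let $L_i=x_1+\tau\ell_i$, where $\ell_1,\ell_2,\ell_3\in\langle x_2,x_3\rangle$ are affinely independent. For $\tau\neq0$, the forms $F$ obtained in this way lie in a single $G$-orbit. We have
\[W_F=H\cdot\big(Q\,I_3+L_1L_2L_3\,W_Q\big),\qquad H=\prod L_i^{d_i-1},\quad I=(L_1L_2,L_1L_3,L_2L_3).\]
The ideal $I$ contains $L_1L_2$, $L_1(\ell_2-\ell_3)$ and $L_2(\ell_1-\ell_3)$. As $\tau\to0$, these tend to a basis of $x_1\langle x_1,x_2,x_3\rangle$. It also contains
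\[\Delta=(\ell_1-\ell_2)(\ell_1-\ell_3)(\ell_2-\ell_3)=\tau^{-3}(L_1-L_2)(L_1-L_3)(L_2-L_3).\]
Let $H_0$ be the value of $H$ at $\tau=0$. The limit of $W_F$ then contains $H_0Q\Delta$ and
\[U=H_0\cdot\big(x_1Q\langle x_1,x_2,x_3\rangle S_1+x_1^3W_Q\big).\]
The two spaces in the bracket have dimensions $3n-3$ and $(t-3)(n-1)+1$, and they meet in $\langle x_1^3Q\rangle$. So $\dim U=N-1$. Both consist of multiples of $x_1$, while $Q\Delta$ does not involve $x_1$. Hence the limit is $U\oplus\langle H_0Q\Delta\rangle$, and two non-proportional choices of $\Delta$ give distinct limits. By Remark \ref{flexREM}, the list $(W_F)$ is flexible, with $\dim U'=N+1$.

Suppose that $r$ copies of $W_F$ are dependent. By Lemma \ref{approxLEM} we have $rN>D-N^2$, and so $r\geq3(N+1)^2$. We apply Lemma \ref{exactLEM} with $q=r$ and $\kappa=\lambda=(N+1)^2$. Property (a) holds by Lemma \ref{approxLEM}(1). For (b), let $|\cC|>D+\lambda$ and remove $N+1$ members of $\cC$ of largest dimension. The remaining list is dependent, so it becomes spanning after at most $N$ repetitions of its members. Each of its members is contained in each removed member, since $U\subset U'$. Thus $\cC$ is spanning, and the first assertion is proved.

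For $n\geq5$ and $d\geq4$, the inequality $D\geq3(d(n-1)+2)^3$ fails only finitely often. Indeed, let $u\leq v$ be the numbers $n-1$ and $d$. If $4\leq u\leq6$, we compare $\beta(4,v)$ with $3(6v+2)^3$. If $u\geq7$, we compare $\beta(7,v)$ with $3(v^2+2)^3$.

The other cases with $d\geq3$ follow from known results. For $t=1$, the variety $\XX_M$ is non-defective unless $(n,d)$ is $(3,4)$, $(4,4)$, $(5,4)$ or $(5,3)$, by \cite{AH95}. For $M=Z_1^{d-1}Z_2$ it is non-defective unless $d=3$ and $3\leq n\leq5$, by \cite{AV18}. This extends to every $M$ with $t=2$ by \eqref{limitEQ}, since $W_F$ tends to $W_{x_1^{d-1}x_2}=x_1^{d-2}\langle x_1,x_2\rangle S_1$ when $L_1=x_1$ and $L_2=x_1+\tau x_2$. Finally, for $M=Z_1\cdots Z_d$, the variety $\XX_M$ is the whole space if $n\leq2$, and it is non-defective if $n=3$, by \cite{Abo14}, and if $n=4$ or $d=3$, by \cite{TV21}. This gives (1) and (2).
\end{proof}\subsection{Varieties of reducible forms and of powers}

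Corollary \ref{rankCOR} applies to every family of forms that depends on polynomially many parameters.

\begin{cor}\label{reducibleCOR}
For each $e\geq1$ there is a constant $c(e)$ such that, for $n,d\geq c(e)$, every irreducible $GL_n$-invariant variety $\XX\subset\PP(S_d)$ with $\dim\XX<(nd)^e$ is non-defective.
\end{cor}
\begin{proof}
Let $u=288e+1$ and $v=\max\{n-1,d\}$. If $n,d>u!$, then
\[D\geq\beta(u,v)\geq(v+1)^u/u!\geq(v+1)^{288e}\geq(nd)^{144e}.\qedhere\]
\end{proof}

This covers the varieties of reducible forms of \cite{CGG19} whose factors have degree at most $e$, also with prescribed multiplicities. With $e=2$ it covers determinants of $d\times d$ matrices of linear forms, compare \cite{CG15}.

Ottaviani's conjecture, see \cite[Conjecture 1.2]{LORS} and \cite{BS26}, predicts for $h\geq3$ and $e\geq2$ that the least number of $h$-th powers of forms of degree $e$ adding up to the generic form of degree $he$ is $\lceil\dim S_{he}/\dim S_e\rceil$.

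\begin{cor}\label{powersCOR}
Ottaviani's conjecture holds in any number of variables if $h\geq(e+1)^{144}$. For fixed $e$ and $h>144$, it holds for all large $n$.
\end{cor}
\begin{proof}
We use Corollary \ref{rankCOR} with $N=\beta(n-1,e)$ and $D=\beta(n-1,he)$. In the first case, convexity gives $(1+e/i)^{144}\leq1+(e+1)^{144}/i\leq1+he/i$ for all $i\geq1$, and we multiply over $1\leq i\leq n-1$. In the second case, $D$ is a polynomial in $n$ of greater degree than $N^{144}$.
\end{proof}

\subsection{On the Hilbert function of general unions}

Finally we state Theorem \ref{mainthm} in its apolar form. For a subscheme $Y\subset\PP^{n-1}=\mathrm{Proj}\,T$ we write $HF(Y,d)=\dim(T/I_Y)_d$.

\begin{cor}\label{schemesCOR}
Let $Y_1,\ldots,Y_r\subset\PP^{n-1}$ be arbitrary closed subschemes such that $HF(Y_i,d)^{144}\leq D$ for all $i$. Then, for general $g_i\in GL_n$,
\[HF(g_1Y_1\cup\cdots\cup g_rY_r,d)=\min\Big\{\sum HF(Y_i,d),\ D\Big\}.\]
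\end{cor}
\begin{proof}
Let $W_i\subset S_d$ be the annihilator of $(I_{Y_i})_d$. It has dimension $HF(Y_i,d)$, and the annihilator of the degree $d$ part of the ideal of the union is $\sum g_iW_i$.
\end{proof}

For fat points of bounded multiplicity and $d\gg0$, this is the case of projective space in the asymptotic theorem of Alexander and Hirschowitz \cite{AH00}. Corollary \ref{schemesCOR} allows any zero-dimensional schemes of length at most $N$, and for $n\geq3$ it applies to them in every degree $d\geq2N^{72}$.

\begin{thebibliography}{CCGO17}

\bibitem[Abo14]{Abo14}
H.~Abo.
\newblock Varieties of completely decomposable forms and their secants.
\newblock {\em J. Algebra}, 403:135--153, 2014.

\bibitem[ABGO24]{ABGO}
H.~Abo, M.C. Brambilla, F.~Galuppi, and A.~Oneto.
\newblock Non-defectivity of Segre--Veronese varieties.
\newblock {\em Proc. Amer. Math. Soc. Ser. B}, 11, 2024.

\bibitem[AV18]{AV18}
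H.~Abo and N.~Vannieuwenhoven.
\newblock Most secant varieties of tangential varieties to Veronese varieties are nondefective.
\newblock {\em Trans. Amer. Math. Soc.}, 370:393--420, 2018.

\bibitem[\AA dl88]{Adl88}
B.~\AA dlandsvik.
\newblock Varieties with an extremal number of degenerate higher secant varieties.
\newblock {\em J. Reine Angew. Math.}, 392:16--26, 1988.

\bibitem[AH95]{AH95}
J.~Alexander and A.~Hirschowitz.
\newblock Polynomial interpolation in several variables.
\newblock {\em J. Algebraic Geom.}, 4(2):201--222, 1995.

\bibitem[AH00]{AH00}
J.~Alexander and A.~Hirschowitz.
\newblock An asymptotic vanishing theorem for generic unions of multiple points.
\newblock {\em Invent. Math.}, 140:303--325, 2000.

\bibitem[AB11]{AB11}
E.~Arrondo and A.~Bernardi.
\newblock On the variety parameterizing completely decomposable polynomials.
\newblock {\em J. Pure Appl. Algebra}, 215(3):201--220, 2011.

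\bibitem[Bal24]{Bal24}
E.~Ballico.
\newblock On the non-defectivity of Segre--Veronese embeddings.
\newblock {\em Math. Z.}, 308, 2024.

\bibitem[BC23]{BC23}
A.~Taveira Blomenhofer and A.~Casarotti.
\newblock Nondefectivity of invariant secant varieties.
\newblock Preprint arXiv:2312.12335, 2023.

\bibitem[BS26]{BS26}
D.~Brosch and B.~Shapiro.
\newblock A uniform bound for sums of powers of complex forms.
\newblock Preprint arXiv:2612.09441, 2026.

\bibitem[CCG11]{CCG11}
E.~Carlini, M.V. Catalisano, and A.V. Geramita.
\newblock The solution to Waring's problem for monomials.
\newblock Preprint, arXiv, October 2011.

\bibitem[CCGO15]{CCGO}
M.V. Catalisano, L.~Chiantini, A.V. Geramita, and A.~Oneto.
\newblock Waring-like decompositions of polynomials, 1.
\newblock Preprint arXiv:1511.07789, 2015.

\bibitem[CGG+19]{CGG19}
M.V. Catalisano, A.V. Geramita, A.~Gimigliano, B.~Harbourne, J.~Migliore, U.~Nagel, and Y.S. Shin.
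\newblock Secant varieties of the varieties of reducible hypersurfaces in $\PP^n$.
\newblock {\em J. Algebra}, 528:381--438, 2019.

\bibitem[CG15]{CG15}
L.~Chiantini and A.V. Geramita.
\newblock Expressing a general form as a sum of determinants.
\newblock {\em Collect. Math.}, 66:227--242, 2015.

\bibitem[CH03]{CH03}
A.~Conca and J.~Herzog.
\newblock Castelnuovo--Mumford regularity of products of ideals.
\newblock {\em Collect. Math.}, 54:137--152, 2003.

\bibitem[DH26]{DH26}
T.H. Dinh and T.H. H\`a.
\newblock Frobenius dilation of Hilbert function, Demailly's conjecture, and varieties of powers.
\newblock Preprint arXiv:2609.06767, 2026.

\bibitem[GM19]{GM19}
F.~Galuppi and M.~Mella.
\newblock Identifiability of homogeneous polynomials and Cremona transformations.
\newblock {\em J. Reine Angew. Math.}, 757:279--308, 2019.

\bibitem[HH82]{HH82}
R.~Hartshorne and A.~Hirschowitz.
\newblock Droites en position g\'en\'erale dans l'espace projectif.
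\newblock In {\em Algebraic Geometry (La R\'abida, 1981)}, volume 961 of {\em Lecture Notes in Mathematics}, pages 169--188. Springer, 1982.

\bibitem[LORS19]{LORS}
S.~Lundqvist, A.~Oneto, B.~Reznick, and B.~Shapiro.
\newblock On generic and maximal $k$-ranks of binary forms.
\newblock {\em J. Pure Appl. Algebra}, 223:2062--2079, 2019.

\bibitem[Nen17]{Nen17}
G.~Nenashev.
\newblock A note on Fr\"oberg's conjecture for forms of equal degrees.
\newblock {\em C. R. Math. Acad. Sci. Paris}, 355:272--276, 2017.

\bibitem[TV21]{TV21}
D.A. Torrance and N.~Vannieuwenhoven.
\newblock All secant varieties of the Chow variety are nondefective for cubics and quaternary forms.
\newblock {\em Trans. Amer. Math. Soc.}, 374:4815--4838, 2021.

\end{thebibliography}

\end{document}
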